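# Thermodynamics of a dilute Bose gas above the transition temperature: expansion to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional Bose gas with an arbitrary repulsive potential of finite range $R$, hard spheres included, above the transition temperature of the ideal gas. We prove that, in the thermodynamic limit, the chemical potential, pressure, entropy and specific heat have asymptotic expansions to all orders in $R/\lambda$ and $\ln(R/\lambda)$, where $\lambda$ is the thermal wavelength. The third-order term and the first logarithm are obtained explicitly at arbitrary degeneracy. They depend only on the scattering length and the effective range.

## 1. Introduction

The normal phase of a dilute Bose gas is the reference state for thermometry and for measurements of the equation of state of ultracold atoms. Its theory goes back to Huang, Yang and Luttinger [1] and to Lee and Yang [2]. They found the pressure at any fugacity $z<1$ to second order in $a/\lambda$, where $a$ is the scattering length. Higher orders were studied for individual virial coefficients [3, 4], where logarithms appear [4], as they do in the ground-state energy [5–7]. More recently, the first-order equation of state was extended to all partial waves [8].

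Bulakhov, Peletminskii, Slyusarenko and Sotnikov [9] treated local and non-local potentials by thermodynamic perturbation theory up to second order. Such an expansion requires a weak potential and comes without an error estimate. In addition, their term $\Omega_2''$ omits the imaginary-time factor $\exp[\tau(\varepsilon_{p_1}+\varepsilon_{p_2}-\varepsilon_{p_3}-\varepsilon_{p_4})]$. Rigorous results above the transition temperature have reached only the first order. They include the free-energy asymptotics of Seiringer and Yin [10, 11] and the density bounds of Refs. [12, 13]. The next correction obtained in Ref. [14] is an upper bound on a term that is absent in the normal phase.

In this paper, we prove that the expansion exists to all orders for repulsive potentials of any strength, and we evaluate it up to an error $O((R/\lambda)^4)$. To our knowledge, both the all-order result and the third-order term at arbitrary fugacity are new. The argument combines a flow equation of the Wilson–Polchinski type [15, 16], the Feshbach reduction [17], and a cluster expansion with Wiener-sausage estimates [18, 19].

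## 2. Formalism

Let us consider spinless bosons in a periodic cube of side $L$, with

$$
H=H_0+V=\sum_i\frac{p_i^2}{2m}+\sum_{i<j}v(|x_i-x_j|),\qquad 0\le v\le\infty,\quad v(r)=0\ \ (r>R). \tag{1}
$$

An unbounded $v$ is understood as the limit of its truncations. This class contains hard spheres and the semitransparent spheres of Ref. [9] of any height. The scattering length and the effective range $r_e$ are defined by the regular solution of $u''=mvu/\hbar^2$:

$$
u(r)=r-a\ \ (r\ge R),\qquad a^2r_e=2\int_0^R[(r-a)^2-u^2]\,dr .
$$

We use the notation

$$
\lambda=\sqrt{2\pi\hbar^2/mT},\quad \epsilon=\sqrt{2\pi}\,R/\lambda,\quad x=a/\lambda,\quad g_s(z)=\sum_{j\ge1}z^j/j^s .
$$

Let $\Xi_L$ be the grand partition function. For a given shape $mR^2v(Rr)/\hbar^2$ of the potential, the reduced pressure $\Phi=\lambda^3P/T=\lambda^3\lim L^{-3}\ln\Xi_L$ depends only on $z$ and $\epsilon$.

**Main result.** *Let $z$ range over a compact subset of $(0,1)$. For every $J$, as $\epsilon\to0$,*

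$$
\Phi=g_{5/2}(z)+\sum_{j=1}^{J-1}\epsilon^j\,\Phi_j(z,\ln\epsilon)+O(\epsilon^J|\ln\epsilon|^J). \tag{2}
$$

*Here $\Phi_j$ is smooth in $z$ and is a polynomial in $\ln\epsilon$ of degree at most $\max(0,j-3)$. The error is uniform in the shape of $v$, and the expansion can be differentiated any number of times by $\partial_z$ and $\epsilon\partial_\epsilon$. Its first terms are*

$$
\begin{aligned}
\Phi={}&g_{5/2}-2x\,g_{3/2}^2+8x^2\big(g_{1/2}g_{3/2}^2+F\big)\\
&+X-32x^3\Big(g_{1/2}^2g_{3/2}^2+\tfrac13g_{-1/2}g_{3/2}^3+g_{3/2}\,zF'\Big)\\
&+Bx^4g_{3/2}^3\ln(1/\epsilon)+O(\epsilon^4),\qquad B=32(4\pi-3\sqrt3).
\end{aligned}\tag{3}
$$

The first line is the result of Refs. [1, 2]. The functions in (3) are

$$
F=\sum_{r,s,t\ge1}\frac{z^{r+s+t}}{\sqrt{rst}\,(r+s)(r+t)},\qquad
X=-\frac{16}{3}x^3(\mathcal L_3+2\mathcal K)-\frac{3\pi a^2r_e}{\lambda^3}g_{3/2}g_{5/2}, \tag{4}
$$

$$
\mathcal L_k=\sum_{N}z^N\sum_{M}\int_{w_i>|M_i|}\delta\Big(N-\sum_iw_i\Big)\Big(N-\sum_i\frac{M_i^2}{w_i}\Big)^{-3/2}\prod_{i=1}^k\frac{dw_i}{w_i^{3/2}}, \tag{5}
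$$

$$
\mathcal K=\sum_{N_1,N_2,N_3,j\ge1}\frac{z^{N_1+N_2+N_3}}{(N_1N_2N_3)^{3/2}}\int_{0<t_i<N_i}\frac{\delta(j-\sum_it_i)\,d^3t}{\big[\sum_it_i(1-t_i/N_i)\big]^{3/2}} . \tag{6}
$$

In (5), $M\in\mathbb Z^k$ and $N-\sum|M_i|$ is a positive even integer. For $M_i=0$, the singularity at $w_i=0$ is defined by analytic continuation in the exponent of $w_i$. The coefficients of these series grow at most polynomially, so the series converge for $z<1$.

In the proof we set $\hbar=m=T=1$, so that the range of $v$ is $\epsilon$. We first take $v$ bounded; no constant will depend on its height. The symbol $O(\epsilon^{J-})$ means $O(\epsilon^{J-\delta})$ for every $\delta>0$. We repeatedly use the interpolation inequality on a fixed interval or rectangle,

$$
\|f\|_{C^i}\le C\|f\|_{C^0}^{1-i/s}\|f\|_{C^s}^{i/s},\qquad i<s. \tag{7}
$$

### 2.1. Few-body amplitudes

Take a fixed number $N$ of distinguishable particles in $\mathbb R^3$. Let $\Gamma$ be a set of pairs and $V_\Gamma$ the sum of their potentials. Choose a smooth function $\gamma$ on $[0,\infty)$ with $0<\gamma(y)\le1/y$ and $\gamma(y)=1/y$ for $y\ge1$. Define

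$$
\mathcal A_\Lambda=V_\Gamma(1+G_\Lambda V_\Gamma)^{-1},\qquad G_\Lambda=\Lambda^{-2}\gamma\big((H_0+\kappa^2)/\Lambda^2\big). \tag{8}
$$

Replacing $G_\Lambda$ by $G=(H_0+\kappa^2)^{-1}$ gives the ordinary $T$-matrix $\mathcal A$ at energy $-\kappa^2$. By Appendix A and scaling,

$$
\langle k|\mathcal A_\Lambda|k'\rangle=\sum_\xi\delta_\xi(k-k')\,\Lambda^{-d}\,\tau_\xi(\epsilon\Lambda;p/\Lambda),\qquad d=3(N-|\xi|)-2\ge1. \tag{9}
$$

Here $\xi$ runs over partitions of the particles into $|\xi|<N$ clusters, $\delta_\xi$ conserves the momentum of each cluster, and $p=(k,k',\kappa)$. For $\rho\le1$, Appendix A gives $\tau_\xi(\rho;p)=O(\rho^{1-})$ in every $C^s(\mathbb B)$, where $\mathbb B$ is the convex set $\max(H_0(k),H_0(k'))+\kappa^2\le1$.

The identity $\partial_\Lambda\mathcal A_\Lambda=-\mathcal A_\Lambda(\partial_\Lambda G_\Lambda)\mathcal A_\Lambda$ becomes

$$
(\rho\partial_\rho-d-p\cdot\partial_p)\,\tau=S\equiv\tau*\tau . \tag{10}
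$$

The star denotes the operator product with $2(y\gamma)'$, $y=H_0+\kappa^2$, inserted between the factors. This insertion vanishes for $y\ge1$, so the product is a bounded bilinear map on $C^s(\mathbb B)$. Integration of (10) gives

$$
\tau(\rho;p)=\rho^d\tau(1;\rho p)-\int_\rho^1\frac{d\rho'}{\rho'}\Big(\frac{\rho}{\rho'}\Big)^dS\Big(\rho';\frac{\rho}{\rho'}p\Big). \tag{11}
$$

We claim that for every $J$, in every $C^s(\mathbb B)$,

$$
\tau=\sum_{1\le j<J}\rho^j\tau_j(\ln\rho;p)+O(\rho^{J-}), \tag{12}
$$

where the $\tau_j$ are polynomials in $\ln\rho$. The case $J=1$ is the bound just quoted. If (12) holds for $J$, then $S$ is a sum of terms $\rho^j\ln^q\!\rho\,f(p)$ with $j\le J$, plus a remainder $O(\rho^{J+1-})$. Put $l=\max(0,J+1-d)$. Split each of these into its Taylor terms in $p$ of degree $i<l$ and a Taylor remainder, and substitute in (11).

- A Taylor term $S_i$ contributes $-\rho^{d+i}\int_\rho^1\rho'^{-d-i-1}S_i\,d\rho'$. For the explicit terms of $S$, this is a sum of powers times logarithms. For the remainder of $S$, the integral extends to zero with a total error $O(\rho^{J+1-})$, because $d+i\le J$.
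- The Taylor remainder $f^>$ of an explicit term contributes $-\rho^j\int_\rho^1u^{d-j-1}\ln^q(\rho/u)f^>(up)\,du$. Since $f^>(up)=O(u^l)$ in $C^s$, this integral extends to zero with the same error.
- The Taylor remainder of the remainder of $S$ contributes $O(\rho^{J+1-})$, because $d+l\ge J+1$.

The first term of (11) is expanded by Taylor's formula. This proves (12) for $J+1$.

With $\ell=\ln\rho$, the coefficients satisfy

$$
(j-d+\partial_\ell-p\cdot\partial_p)\,\tau_j=\sum_{i=1}^{j-1}\tau_i*\tau_{j-i}. \tag{13}
$$

A smooth homogeneous function is a polynomial. Hence for $j<d$ this equation determines $\tau_j$ uniquely and does not raise the degree in $\ell$. For $j\ge d$ it raises the degree by at most one.

The components with $d=1$ are two-body amplitudes. Without the cutoff they depend on the relative momenta $k,k'$ and on $s$, which is $\kappa^2$ plus the kinetic energy of the spectators and of the pair's centre of mass. Expanding the plane waves and the free kernel $e^{-\sqrt s\,r}/4\pi r$ on the support of $v$ gives a power series in $\epsilon$:

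$$
\mathcal A_2=4\pi a(1+a\sqrt s+a^2s)+c_1(k^2+k'^2)+c_2\,k\cdot k'+c_3s+O(\epsilon^4),\qquad c_i\propto\epsilon^3. \tag{14}
$$

Comparison with the effective-range expansion at $s=-k^2$ gives $2c_1-c_3=2\pi a^2r_e$. Since $\mathcal A_\Lambda=\mathcal A[1-(G-G_\Lambda)\mathcal A]^{-1}$, these components contain no logarithms. All other components have $d\ge4$. Equation (13) therefore implies the following.

**(i)** The terms of order $\epsilon$, $\epsilon^2$ and $\epsilon^3$ are $a$, $a^2$ and $a^3$ times kernels independent of $v$, plus the polynomial with coefficients $c_i$.

**(ii)** By induction, the degree of $\tau_j$ in $\ell$ is at most $\max(0,j-3)$.

**(iii)** The first logarithm occurs at order $\epsilon^4$. When all pairs interact, Appendix C shows that it is

$$
2\pi B\,a^4\ln\epsilon\sum_{i<j<l}\delta(x_i-x_j)\,\delta(x_i-x_l). \tag{15}
$$

### 2.2. Spectrum in a box

Restrict $\epsilon$ to a window $[\epsilon_0/4,\epsilon_0]$ and take $L=\ln^2(1/\epsilon_0)$. Powers of $L$ are then harmless, and $e^{-cL}$ is smaller than any power of $\epsilon$.

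Call a quantity *expandable* if, for every $J$, it equals $\sum_{j<J}\epsilon^jA_j(\ln\epsilon)+O(\epsilon^{J-})$ in norm on the window. The polynomials $A_j$ must have degrees as in (ii), and their coefficients must be bounded by powers of $L$. This property is preserved by products, by sums of $L^C$ terms, and by Neumann series with ratio $O(\epsilon^{1-})$.

Let $N\le L^4$ and $1\le\kappa^2\le2L^6$. Let $\mathcal P$ project on $H_0\le L^6$, and put $\mathcal Q=1-\mathcal P$.

*Reduction to a few particles.* The Feynman–Kac weight of $e^{-tH}$ is $\prod_\alpha(1-\chi_\alpha)$, where $\chi_\alpha=1-\exp[-\int_0^tv(r_\alpha)]\in[0,1]$ for the pair $\alpha$. With $\chi_\Gamma=\prod_{\alpha\in\Gamma}\chi_\alpha$, the Bonferroni inequality reads

$$
\Big|\prod_\alpha(1-\chi_\alpha)-\sum_{|\Gamma|<M}(-1)^{|\Gamma|}\chi_\Gamma\Big|\le\sum_{|\Gamma|=M}\chi_\Gamma . \tag{16}
$$

A set of $M$ pairs involves at most $2M$ particles. In the coordinates of these particles, a function in the range of $\mathcal P$ is bounded by $L^C$ times its $L^2$ norm. The other particles evolve by a contraction. Thus each $\chi_\Gamma$ on the right of (16) contributes at most $L^C\int e^{-t}\langle\chi_\Gamma\rangle\,dt$ to the norm of the error in $\mathcal P(H+\kappa^2)^{-1}\mathcal P$. The average is over paths with uniformly distributed starting points.

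The set $\Gamma$ contains a forest with at least $\sqrt{2M}-1$ edges. Integrate over the starting points along this forest, at fixed increments of the paths. Each edge gives at most the volume of the $\epsilon$-neighbourhood of a relative path, whose $q$-th moment is at most $C[\epsilon(1+t)]^q$ (Appendix B). There are at most $L^{8M}$ sets $\Gamma$. By Hölder's inequality, the total error is $O(\epsilon^J)$ if $M$ is large enough.

A retained term $(-1)^{|\Gamma|}\chi_\Gamma$ gives an alternating sum, over $\Gamma'\subset\Gamma$, of the resolvents with interaction $V_{\Gamma'}$. Particles outside $\Gamma$ only shift $\kappa^2$. Paths that travel a distance comparable to $L$ contribute $O(e^{-cL})$, and for all other paths the clusters unfold into $\mathbb R^3$. Up to this error, the plane-wave matrix elements for $\Gamma\neq\emptyset$ are therefore alternating sums of the infinite-space kernels $-G\mathcal AG$, with normalized Kronecker symbols in place of $\delta_\xi$.

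Now take $\Lambda^2=4L^6$ and write $\mathcal A=\mathcal A_\Lambda[1+(G-G_\Lambda)\mathcal A_\Lambda]^{-1}$. The function $G-G_\Lambda$ lies between 0 and 1 and is supported in $H_0+\kappa^2\le\Lambda^2$. The Neumann series thus converges in the supremum norm of the kernels, with ratio $O(\epsilon^{1-})$. By (12), $\mathcal P(H+\kappa^2)^{-1}\mathcal P$ is expandable.

*Continuation to positive energies.* The Feshbach formula states that

$$
\mathcal P(H-E)^{-1}\mathcal P=[H_0+W(E)-E]^{-1},\qquad W(E)=\mathcal PV\mathcal P-\mathcal PV\mathcal Q(\mathcal QH\mathcal Q-E)^{-1}\mathcal QV\mathcal P. \tag{17}
$$

Hence $W(-\kappa^2)$ is expandable and is $O(\epsilon^{1-})$. Since $\mathcal QH\mathcal Q\ge L^6$, the operator $W(E)$ is analytic for $|E|\le L^6/2$. There the spectral theorem gives

$$
\|W(E)-W(-L^6)\|\le9\,\|W(-2L^6)-W(-L^6)\|,
$$

so $\|W(E)\|\le1$.

Interpolate $W$ by a polynomial of degree $\lfloor L\rfloor$ at the Chebyshev points of $[-L^6/4,-1]$. The disc $|E|\le2L^4$ lies inside the Bernstein ellipse of this interval with parameter $1+C/L$. On this disc the interpolation error is therefore $O(e^{-cL})$, and the absolute values of the interpolation weights sum to $O(\ln L)$ [20]. Consequently, $W(E)$ is expandable uniformly for $|E|\le2L^4$.

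*Partition function.* Restrict to symmetric wave functions. The levels $e$ of $H_0$ are multiples of $2\pi^2/L^2$, and $\|W\|\ll L^{-2}$. Every eigenvalue of $H$ below $L^4$ thus lies within $L^{-2}$ of such a level.

For a level $e\le L^4$ of multiplicity $n_e$, eliminate the other levels from (17) by a second Schur complement. This is a Neumann series, and it gives an expandable $n_e\times n_e$ matrix $W_e(E)$. By the argument principle, $H$ has exactly $n_e$ eigenvalues $E_i$ in the disc $|E-e|<L^{-2}$, and

$$
\sum_ie^{-E_i}=n_ee^{-e}+\frac1{2\pi i}\oint e^{-E}\,{\rm Tr}\ln\Big[1+\frac{W_e(E)}{e-E}\Big]dE. \tag{18}
$$

The right side divided by $n_ee^{-e}$ is expandable, because the normalized trace is bounded by the operator norm.

Since $V\ge0$, the min–max principle bounds the contribution of all remaining states by that of the ideal-gas states with $N>L^4$ or $H_0>L^4$. For $z<1$ this is at most $e^{CL^3-cL^4}$. Average (18) with the ideal-gas weights and take the logarithm. It follows that $\ln(\Xi_L/\Xi_L^0)$ is expandable, where $\Xi_L^0$ refers to the ideal gas.

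### 2.3. Thermodynamic limit

Appendix B shows that, uniformly in small $\epsilon$,

$$
|\Phi-\lambda^3L^{-3}\ln\Xi_L|\le Ce^{-cL},\qquad |\partial_z^i(\epsilon\partial_\epsilon)^j\Phi|\le C_{ij}. \tag{19}
$$

On each window, $\Phi$ is therefore within $O(\epsilon_0^{J-})$ of the space spanned by $\epsilon^j\ln^q\epsilon$ with $j<J$ and $q\le\max(0,j-3)$. This space is finite-dimensional and invariant under dilations of $\epsilon$.

As the approximant, take the orthogonal projection of $\Phi$ on this space in $L^2(d\epsilon/\epsilon)$ over the window. By (19) and (7), every derivative of the error is also $O(\epsilon_0^{J-})$.

Let $\epsilon_0=2^{-i}$. Consecutive approximants agree to this accuracy on the overlap of their windows. Their coefficients of $\epsilon^j\ln^q\epsilon$ therefore differ by $O(\epsilon_0^{J-j-})$, together with all $z$-derivatives. These differences are summable over $i$. The coefficients thus converge, and their limits give an expansion with error $O(\epsilon^{J-})$. Using it with $J+1$ in place of $J$ proves (2) and its differentiability.

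The same comparison shows that the coefficients found in Section 2.2 converge to those in (2). The steps leading to (18) preserve the structure (i)–(iii). The polynomial in (14) and the operator (15) enter at first order, as minus their ideal-gas averages at $E=H_0$.

For bosons, the $c_2$ term cancels between the direct and exchange averages. The rest of the polynomial equals $2\pi a^2r_ek^2$, and its average is $3\pi a^2r_eg_{3/2}g_{5/2}/\lambda^6$ per unit volume. By Wick's theorem, the sum over triples in (15) has average $g_{3/2}^3/\lambda^9$ per unit volume. Hence

$$
\Phi=g_{5/2}+\sum_{j=1}^3x^jU_j(z)-\frac{3\pi a^2r_e}{\lambda^3}g_{3/2}g_{5/2}+Bx^4g_{3/2}^3\ln\frac1\epsilon+O(\epsilon^4), \tag{20}
$$

where the $U_j$ do not depend on $v$. They can be found from any convenient potential. This is done in Appendix C and gives (3).

Finally, let $v$ be unbounded. As its truncations increase, $\Xi_L$, $a$ and $a^2r_e$ converge. All the estimates are uniform, including (19), so the result passes to the limit.

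## 3. Main thermodynamic quantities

We now fix the density $n$. Put $D=n\lambda^3=\zeta(3/2)(T_0/T)^{3/2}$, where $T_0$ is the ideal-gas transition temperature, and let $T/T_0$ range over a compact subset of $(1,\infty)$. Throughout this section, $g_s$, $F$ and $X$ are evaluated at the ideal-gas fugacity $z_0$, defined by $g_{3/2}(z_0)=D$. Thus $\partial_D=g_{1/2}^{-1}z_0\partial_{z_0}$.

The free-energy density $f$ is the Legendre transform of the pressure. By (2), the equation $z\partial_z\Phi=D$ can be solved order by order near $z_0$. Hence $f$ also has a complete, differentiable expansion, and so do all the quantities below. The transform of (3) is

$$
\frac{\lambda^3f}{T}=D\ln z_0-g_{5/2}+2xD^2-8x^2F-X-Bx^4D^3\ln\frac1\epsilon+O(\epsilon^4). \tag{21}
$$

### 3.1. Chemical potential

From $\mu=\partial f/\partial n$ we obtain

$$
\frac\mu T=\ln z_0+4xD-\partial_D(8x^2F+X)-3Bx^4D^2\ln\frac1\epsilon+O(\epsilon^4). \tag{22}
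$$

The linear term is the shift $2n\nu_0$ of Ref. [9], with $\nu_0=4\pi\hbar^2a/m$. The non-locality of the potential first appears at third order, and there only through $r_e$.

### 3.2. Pressure

The relation $P=n\mu-f$ gives

$$
\frac{\lambda^3P}{T}=g_{5/2}+2xD^2+(1-D\partial_D)(8x^2F+X)-2Bx^4D^3\ln\frac1\epsilon+O(\epsilon^4). \tag{23}
$$

At small fugacity, the integrals in (5) and (6) give

$$
\mathcal L_3=-\frac{3\pi}{8}z^2-\frac{27\pi}{32\sqrt2}z^3+\dots,\qquad \mathcal K=\sqrt2\,\pi z^3+\dots
$$

For hard spheres, $r_e=2a/3$ and $X=-\frac{55\sqrt2\pi}{6}x^3z^3+O(z^4)$. The cancellation of the $z^2$ term is a check on (4). It is required by the exact phase shift $\delta_0=-ka$, which has no cubic term.

The expansion of the third virial coefficient in Ref. [3] involves a further length that cannot be inferred from scattering data. No such length survives in (23), since the constants $c_i$ enter only through their on-shell combination.

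### 3.3. Entropy and specific heat

At fixed $n$ we have $x\propto T^{1/2}$ and $D\propto T^{-3/2}$. With $\Theta=\frac32D\partial_D$, the entropy and specific heat per unit volume are

$$
\lambda^3s=\tfrac52g_{5/2}-D\ln z_0+8x^2(\tfrac72-\Theta)F+(4-\Theta)X+O(\epsilon^4), \tag{24}
$$

$$
\lambda^3c_V=\tfrac{15}4g_{5/2}-\frac{9D^2}{4g_{1/2}}+8x^2(\tfrac52-\Theta)(\tfrac72-\Theta)F+(3-\Theta)(4-\Theta)X+O(\epsilon^4). \tag{25}
$$

Both the linear term and the logarithm drop out, because their coefficients in $f$ do not depend on temperature.

## 4. Conclusion

We have shown that the thermodynamics of a dilute repulsive Bose gas at fixed $T/T_0>1$ has an asymptotic expansion to all orders, whatever the strength of the potential. The scattering length and the effective range determine all four main thermodynamic quantities up to $O(\epsilon^4)$. The logarithm in (3) shows that a pure power series cannot be continued beyond third order.

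The estimates are not uniform as $T\to T_0$, so they do not describe the critical region. We do not claim that the series converges, and we have not evaluated the non-logarithmic term of order $\epsilon^4$.

## Appendix A. Few-body amplitudes: structure in momentum space

Set $\Lambda=1$, let the range be $\rho\le1$, and let $|\kappa|\le2$. Put $h=G_1^{-1}$, which is comparable to $1+H_0$, and $\mathcal R_\Gamma=(h+V_\Gamma)^{-1}$. The amplitude (8) is then $\mathcal A_\Gamma=h-h\mathcal R_\Gamma h$. It is the sum, over nonempty subsets of $\Gamma$, of the connected parts

$$
\mathcal A^c_\Gamma=\sum_{\Gamma'\subset\Gamma}(-1)^{|\Gamma\setminus\Gamma'|}\mathcal A_{\Gamma'} .
$$

Let $K(Y,Y')$ be the position-space kernel of $\varphi\mathcal A^c_\Gamma\varphi$, where $\varphi$ is a smooth, compactly supported momentum cutoff. We need three bounds, all uniform in the height of $v$.

*Smallness.* Completing the square gives

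$$
\langle\psi,\mathcal A_\Gamma\psi\rangle=\min_w\big[\langle w,hw\rangle+\langle\psi-w,V_\Gamma(\psi-w)\rangle\big].
$$

Take $w=[1-\prod_{\alpha\in\Gamma}(1-\theta(r_\alpha/\rho))]\psi$, where $\theta$ is smooth, equals 1 for $|r|\le1$, and vanishes for $|r|\ge2$. The second term is then zero. If $\psi$ has bounded momenta, the suprema of $\psi$ and $\nabla\psi$ over $r_\alpha$ are bounded by the $L^2$ norm in that variable. The first term is therefore at most $C\rho\|\psi\|^2$, and so $|K|\le C\rho$.

*Decay in $Y-Y'$.* Let $\mathcal D$ be the form domain of $h+V_\Gamma$, with its form norm. The coordinates commute with $V_\Gamma$. The repeated commutators of $h$ with the coordinates, and its $\kappa$-derivatives, are bounded by $C(1+H_0)^{1/2}$. Hence all such commutators and derivatives of $\mathcal R_\Gamma$ are bounded from $\mathcal D^*$ to $\mathcal D$. It follows that $K$ decays faster than any power of $|Y-Y'|$ and has bounded $\kappa$-derivatives.

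*Decay in $r_\alpha$ for $\alpha\in\Gamma$.* The terms of $\mathcal A^c_\Gamma$ combine into differences $\mathcal R_{\Gamma'\cup\alpha}-\mathcal R_{\Gamma'}$. Write

$$
(\mathcal R_{\Gamma'\cup\alpha}-\mathcal R_{\Gamma'})\psi=\mathcal R_{\Gamma'}\theta(r_\alpha)\sigma,\qquad \sigma=-v(r_\alpha)\mathcal R_{\Gamma'\cup\alpha}\psi .
$$

Let $\mathcal D$ now refer to $\Gamma'$. The left side is bounded in $\mathcal D$ by $C\|\psi\|$, so $\sigma$ is bounded in $\mathcal D^*$. Any monomial in $r_\alpha$ can be commuted through $\mathcal R_{\Gamma'}$ and absorbed by $\theta$. Thus $K$ decays faster than any power of $|r_\alpha|$.

Taking geometric means of these bounds and applying (7) in $\kappa$, we obtain, for all $s$, $q$ and $\delta>0$,

$$
|\partial_\kappa^sK|\le C\rho^{1-\delta}\Big(1+|Y-Y'|+\sum_{\alpha\in\Gamma}|r_\alpha|\Big)^{-q}.
$$

The kernel is invariant under translation of each connected component of $\Gamma$, and this bound gives rapid decay in all the remaining variables. Its Fourier transform is therefore $\delta_\xi$ times a smooth function whose derivatives are all $O(\rho^{1-})$, as stated in (9).

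## Appendix B. Finite-size corrections

In the Feynman–Kac representation, $\Xi_L$ is the partition function of a gas of Brownian loops $\omega$ of integer duration $k$. Their measure $\nu$ is $z^k/k$ times the bridge measure, times a self-interaction factor not exceeding 1. Their Mayer function satisfies $-1\le\zeta\le0$.

We use Theorem 1 of Ref. [18]. Suppose that $b\ge0$, $\int e^b\,d\nu<\infty$ and $\int|\zeta(\omega,\omega')|e^{b(\omega')}d\nu(\omega')\le b(\omega)$ for all $\omega$. Then the cluster expansion of $\ln\Xi_L$ converges absolutely, and the clusters containing a given $\omega$ have total absolute weight at most $e^{b(\omega)}$.

For a Brownian path of duration $t$, let $n_\epsilon$ count its successive displacements by a distance $\epsilon$. The times between them are independent and scale as $\epsilon^2$. Chebyshev's inequality gives

$$
{\rm Prob}(\epsilon^2n_\epsilon\ge y)\le e^{\vartheta(t-cy)},\qquad 0<\vartheta\le1 .
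$$

The $\epsilon$-neighbourhood of the path has volume at most $C\epsilon^3(1+n_\epsilon)$. This proves the moment bound used in Section 2.2.

For a loop lifted to $\mathbb R^3$, count $n_\epsilon$ on both halves, starting from the two ends, and put $|\omega|=k+\epsilon^2n_\epsilon+{\rm diam}\,\omega$. On either half, the bridge measure is bounded by a constant times the Wiener measure. By the Cauchy–Schwarz inequality, for small $\delta$ the integral of $e^{3\delta|\omega|}$ over bridges with a fixed starting point is at most $Ce^{C\delta k}$. Choose $\delta$ so that $ze^{C\delta}<1$.

Cut each pair of strands of $\omega$ and $\omega'$ at the displacement times of both. This shows that the translations of $\omega'$ for which $\zeta\ne0$ have volume at most

$$
C\epsilon^3(k'n_\epsilon+kn'_\epsilon+kk')\le C\epsilon\,|\omega|\,|\omega'| .
$$

For small $\epsilon$, the convergence criterion therefore holds with $b=\delta|\omega|$, even for the enlarged measure $e^{\delta|\omega|}\nu$. Clusters with $\sum|\omega_i|<L/2$ are the same on the torus and in $\mathbb R^3$. The others contribute at most $Ce^{-\delta L/2}$ per unit volume. This proves the first estimate in (19).

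For the second, let $\beta=1/T$ vary near 1. The derivatives of $\ln\Xi_L$ in $\beta$ and $\ln z$ are cumulants of $H$ and $N$. Since $1\le\Xi_L\le\Xi^0_L\le e^{CL^3}$, we have $\langle e^{\delta(H+N)}\rangle\le e^{CL^3}$ for small $\delta$. Cumulants of order $s$ are thus $O(L^{3s})$.

By (7), the difference between the pressures in boxes of sides $L$ and $2L$ is exponentially small together with each of its derivatives. Summing over dyadic $L$ and using $\epsilon\propto\beta^{-1/2}$ completes the proof of (19).

## Appendix C. Expansion coefficients: explicit form

### C.1. The logarithm

By (13), for $d=4$ the coefficient of $\ell$ in $\tau_4$ is the right side of (13) at $p=0$. The polynomial in (14) enters there only through tree terms, in which it vanishes. We may therefore use the zero-range amplitude $t_\Lambda$, defined by

$$
\frac1{t_\Lambda(s)}=\frac1{4\pi a}+\int\frac{d^3q}{(2\pi)^3}\Big[G_\Lambda(q^2+s)-\frac1{q^2}\Big].
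$$

For $s\ge\Lambda^2$, the integral equals $-\sqrt s/4\pi$.

Consider the multiple-scattering chains $t-tG_\Lambda t+tG_\Lambda tG_\Lambda t-\dots$, in which consecutive pairs are different. Their sum satisfies the flow equation order by order. Through order $a^3$ the integrals converge, so by uniqueness they give the corresponding parts of $\tau_1,\tau_2,\tau_3$. The required source is then the integral of $\Lambda\partial_\Lambda$ applied to the integrands of order $a^4$.

Each such integrand has the form $\Lambda^{-r}I(q/\Lambda)$ on $\mathbb R^r$, so its derivative at $\Lambda=1$ is $-{\rm div}(qI)$. By Gauss's theorem, the source is minus the coefficient of the logarithmic ultraviolet divergence. Only two kinds of chains diverge: those with four vertices, and those with three vertices in which the middle one carries the correction $a\sqrt s$.

A triple of particles has 24 chains of the first kind and 12 of the second, the latter with $s=3q^2/4$. Their large-momentum forms are

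$$
(4\pi a)^4\left[-24\int\frac{d^3q\,d^3q'/(2\pi)^6}{q^2q'^2(q^2+q'^2+q\cdot q')}+12\cdot\frac{\sqrt3}{8\pi}\int\frac{d^3q}{(2\pi)^3q^3}\right].
$$

The logarithmic coefficients of the two integrals are

$$
\frac1{8\pi^4}\int_0^\infty dy\int_{-1}^1\frac{dc}{1+y^2+yc}=\frac1{24\pi^2}\qquad\text{and}\qquad\frac1{2\pi^2}.
$$

The total is $-64\pi(4\pi-3\sqrt3)a^4=-2\pi Ba^4$, the constant known from the ground-state problem [5–7].

Two disjoint pairs have two chains of each kind. The middle denominator is now $q^2+q'^2$, and $s=q^2$. They give $(4\pi a)^4[-1/4\pi^3+1/4\pi^3]=0$. This proves (15).

### C.2. Reduction to weak coupling

Multiply a smooth potential of fixed shape by $\eta\in[0,1]$. The error in (20) is uniform in $\eta$. We show that (20) may be differentiated in $\eta$.

The integral of the pair potential along a Brownian bridge of duration $t_0\le1$ has expectation at most

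$$
C\int_0^{t_0}\min\big\{\epsilon^{-2},\ \epsilon[t(t_0-t)/t_0]^{-3/2}\big\}dt\le C,
$$

whatever the endpoints. By the Markov property, all its moments are bounded. In the box of Section 2.2 we have $\Xi_L\ge\Xi_L^0/2$, so every $\eta$-derivative of $\ln\Xi_L$ is bounded by a power of $L$.

By (19) and (7), the Taylor coefficients in $\eta$ of the box pressure therefore obey (20) with error $O(\epsilon^{4-})$. These coefficients are the usual Matsubara diagrams. They differ from their infinite-volume values by less than any power of $\epsilon$, because the free propagator decays exponentially.

Since $\partial_\eta a|_{\eta=0}$ is a positive multiple of $\epsilon$, the diagrams of orders $\eta,\eta^2,\eta^3$, evaluated up to $o(\epsilon^3)$, determine $U_1,U_2,U_3$ in turn. These diagrams are the particle–particle ladders, the particle–hole triangle, and those with tadpole insertions.

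### C.3. Evaluation of the diagrams

*Ladders.* The pair propagator with total momentum $Q$, relative momentum $k$ and frequency $\omega$ is $\Pi_0+\Pi_1$, where

$$
\Pi_0=\frac1{k^2+s},\qquad \Pi_1=\frac{f_++f_-}{k^2+s},\qquad s=\frac{Q^2}4-2\mu-\omega .
$$

Here $f_\pm$ are the Bose distributions at momenta $Q/2\pm k$. As in Ref. [21], the ladders sum to a logarithm, which we write as

$$
-{\rm Tr}\ln(1+v\Pi_0)-{\rm Tr}\ln(1+\mathcal A_2\Pi_1).
$$

The trace runs over $Q$, $\omega$ and even functions of $k$. The first term contributes to $\Phi$ the Beth–Uhlenbeck expression [22]

$$
\sum_{j\ge1}\frac{z^{2j}}{j^{5/2}}\,\frac{2^{3/2}}{\pi}\int_0^\infty e^{-jk^2}\sum_{l\ {\rm even}}(2l+1)\,\delta_l'(k)\,dk=-2xg_3(z^2)+\Big(2\pi x^3-\frac{3\pi a^2r_e}{\lambda^3}\Big)g_4(z^2)+O(\epsilon^5).
$$

In the second term, write the frequency sum as a contour integral with weight $1/(e^\omega-1)$, at distance $|\mu|$ from the cut. This weight and $f_\pm$ make all integrals converge exponentially. Each Born term of $\mathcal A_2$ obeys (14) on the contour, with a remainder bounded by $\epsilon^4$ times a polynomial in $|k|,|k'|,|s|$. We may therefore substitute (14).

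The terms with $c_i$ are picked up at $s=-k^2$. Together with the $r_e$ term above, they reproduce the effective-range term of (20).

For the other terms, note that $-\sqrt s/4\pi$ is the Laplace transform of $(4\pi t)^{-3/2}$, defined by analytic continuation. They are thus contact ladders with the prescription used in (5). Expand the Bose factors in geometric series, so that each line becomes $z^tp_t$, where $p_t$ is the heat kernel. The two lines of a bubble have durations $(w_i\pm M_i)/2$ with integer $M_i$. The spatial integrals follow from

$$
p_t\,p_{t'}=[2\pi(t+t')]^{-3/2}\,p_{tt'/(t+t')}
$$

and the semigroup property. The ladders then give $16\sum_{k\le3}(-x)^k\mathcal L_k/k$. The terms with all $M_i=0$ equal $-2xg_3(z^2)+2\pi x^3g_4(z^2)$, so they account for the Beth–Uhlenbeck part.

Directly from (5), $\mathcal L_1=g_{3/2}^2/8$. The integrand of $\mathcal L_2$ is a quadratic polynomial to the power $-3/2$. An endpoint $w_1=|M_1|>0$ contributes $[4\sqrt{rst}\,(r+s)(r+t)]^{-1}$, with $r=|M_1|$ and $s,t=(N-r\mp M_2)/2$. An endpoint with $M_1=0$ contributes nothing. The two signs and two endpoints give $\mathcal L_2=F$.

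*Particle–hole triangle.* In the momentum–time representation the propagators are positive, and $|\hat v(q)|\le\hat v(0)$. By dominated convergence, this diagram equals its contact value up to $o(\epsilon^3)$. That value is $-\frac16(8\pi a)^3$ times the trace of three particle–hole bubbles. The lines of a bubble have durations $t_i$ and $N_i-t_i$, and the same Gaussian integration gives $-\frac{32}3x^3\mathcal K$.

*Tadpoles.* A tadpole insertion is the constant $4xg_{3/2}$, with $x$ taken in the first Born approximation, plus a function bounded by $C\epsilon\min\{1,\epsilon^2(1+q^2)\}$. In diagrams of order $\eta^2$ and $\eta^3$, this function contributes $O(\epsilon^4)$. On a thermally weighted line it is $O(\epsilon^3)$ and multiplies a quantity $O(\epsilon)$. On a vacuum line of the two-rung ladder it gives at most

$$
C\epsilon^3\int\frac{\min\{1,\epsilon^2(1+q^2)\}}{(1+q^2)^2}\,d^3q=O(\epsilon^4).
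$$

The constant shifts $\ln z$. Diagrams made only of tadpoles therefore sum to the stationary value of $g_{5/2}(ze^{-y})+y^2/8x$ with respect to $y$, namely

$$
g_{5/2}-2xg_{3/2}^2+8x^2g_{1/2}g_{3/2}^2-32x^3\big(g_{1/2}^2g_{3/2}^2+\tfrac13g_{-1/2}g_{3/2}^3\big)+\dots
$$

Its linear term is the one-rung ladder, already counted. Applied to the two-rung ladder, the shift supplies the Born correction to $x$ in the quadratic term and adds $-32x^3g_{3/2}\,zF'$. Collecting the three classes of diagrams gives the functions $U_j$ in (3).
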